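\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}\newcommand{\fu}{\mathfrak u_\zeta}
\newcommand{\fh}{\mathfrak h}\newcommand{\ft}{\mathfrak t}\newcommand{\fb}{\mathfrak b}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Perf}{\operatorname{Perf}}\newcommand{\Tr}{\operatorname{Tr}}
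\newcommand{\uHom}{\underline{\Hom}}\newcommand{\uEnd}{\underline{\End}}
\newcommand{\St}{\mathrm{St}}\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\Fl}{\mathrm{Fl}}

\begin{document}
\title{On the center of the small quantum group at roots of unity of small, even or bad order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\fu$ be the small quantum group of a simple Lie algebra at a root of unity of order $\ell$, and let $H$ be the target of the quantum Frobenius map. For every $\ell$ greater than the lacing number, we describe the center $Z(\fu)$ as an $H$-module. We show that $\dim Z(\fu)^H$ counts the weights inside the $(h+1)$-fold dilation of the fundamental alcove. The rational Catalan formula for a geometric subalgebra, known for large odd $\ell$, is thereby extended to the whole invariant center and to all these orders.
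\end{abstract}

\section{Introduction}

Let $G^\vee$ be a complex simple simply connected group, with weight lattice $P$, root lattice $Q$, Weyl group $W$ and Coxeter number $h$. Put $f=|P/Q|$. Normalize the invariant form so that $(\alpha,\alpha)$ is $2$ on short roots and $2d$ on long roots, where $d\in\{1,2,3\}$. Let $q$ be a root of unity such that $\zeta=q^2$ has order $\ell>d$. Write $\ell_\alpha$ for the order of $q^{(\alpha,\alpha)}$ and $Q_\ell$ for the lattice spanned by the $\ell_\alpha\alpha$. The fundamental alcove of $W\ltimes Q_\ell$ is
$$\mathbf a=\{\lambda\in P\otimes\mathbb R\mid 0<\langle\lambda,\alpha^\vee\rangle<\ell_\alpha\text{ for all }\alpha>0\}.$$

We consider the two standard factorizable forms of the small quantum group $\fu$.
\begin{itemize}
\item[(O)] $q$ has odd order, prime to $d$ and $f$. Then $\fu$ is Lusztig's Hopf algebra \cite{Lu}, and we put $\Lambda=\ell P$.
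\item[(E)] Every $q^{(\alpha,\alpha)/2}$ has even order. Then $\fu$ is the quasi-Hopf algebra of \cite{Ne}, and we put $\Lambda=Q_\ell$.
\end{itemize}
Every pair $(G^\vee,\ell)$ with $\ell>d$ occurs in at least one of these cases. The group $H$ with character lattice $\Lambda$ and roots $\ell_\alpha\alpha$ acts on the center $Z(\fu)$. In case (O) we have $H\cong G^\vee$. Our main result is a dimension formula for the invariants.

\begin{theorem}\label{thm:main}
In both cases, and for every $\ell>d$,
$$\dim Z(\fu)^H=\frac{|P\cap(h+1)\mathbf a|}{[\Lambda:Q_\ell]}.$$
In case (O) with $\ell$ prime to $h$, this is the rational Catalan number
$$\mathrm{Cat}_W((h+1)\ell-h,h)=\frac1{|W|}\prod_i\big((h+1)\ell-h+e_i\big),$$
where the $e_i$ are the exponents of $W$.
\end{theorem}

The closest earlier results concern a geometric subalgebra of the center. Let $\Gr$ be the affine Grassmannian of the dual group $G$, and let $\gamma=t^{\ell-1}s$ with $s$ regular in a Cartan subalgebra. Let $\Gr^{\gamma,\zeta}$ be the locus in the affine Springer fiber of $\gamma$ fixed by loop rotation by $\zeta$. Hemelsoet, Kivinen and Lachowska \cite[Theorem 1.1]{HKL} proved that $H^*(\Gr^{\gamma,\zeta})^{W\ltimes\Lambda}$ has the Catalan dimension above if $\ell$ is odd, greater than $h$, and prime to $f$, $h$ and $h+1$. The formula was found independently in \cite[Theorem C]{BBASV}. That paper embeds this ring in $Z(\fu)$ and conjectures that the image is the invariant center. The resulting dimension had been confirmed in low rank \cite{LQ,HV}, using the coherent model of \cite{BL}, which also needs $\ell$ odd and greater than $h$. In case (E), the center for $\mathfrak{sl}_2$ is known to have dimension $3\ell-1$ \cite{FGST}.

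We obtain the equality of dimensions predicted in \cite{BBASV}, in a wider range than was conjectured. In simply laced types this range contains every $\ell\ge2$.

\begin{corollary}\label{cor:geom}
If $\ell$ is prime to $d$, then $\dim Z(\fu)^H=\dim H^*(\Gr^{\gamma,\zeta})^{W\ltimes\Lambda}$.
\end{corollary}

Both statements come from a description of the entire center. Let $\fh=\operatorname{Lie}H$, and let $R$ be the coordinate ring of the normalized isospectral commuting variety of $\fh$. Let $F$ be the fiber of $R$ over the origin of $\fh\times\fh$. It is a finite-dimensional $H\times W$-module.

\begin{theorem}\label{thm:center}
In both cases, and for every $\ell>d$, there is an isomorphism of $H$-modules
$$Z(\fu)^*\cong\big(F\otimes\C[P/\Lambda]\big)^W.$$
\end{theorem}

The proof has to cope with the absence of a regular block for small $\ell$, and with weights whose stabilizers are not parabolic. We place $\fu$, up to Morita equivalence, in an equivariant family of algebras over $H$. Localization and global sections functors relate this family to the Grothendieck--Springer resolution. We do not prove a localization theorem. Hochschild homology sees only the class of the composite functor in a Grothendieck group, and this class can be computed at generic $q$. The twisted cocenter of the family is therefore a direct summand of that of the resolution, which is given by a theorem of Ginzburg \cite{Gi}. Finally we identify $F^H$ using an affine Springer fiber and a theorem of Boixeda Alvarez and Losev \cite{BAL}.

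The localization functors go back to \cite{BMR,BK,Ta}. For related uses of the Steinberg block and of quantum Harish-Chandra bimodules, see \cite{Si,Vu}. Twisted Hochschild homology of the Springer resolution is the coherent Springer sheaf of \cite{BCHN}, which was studied through noncommutative resolutions in \cite{Pr}. The final count adapts that of \cite{HKL}.

Our isomorphisms are only linear, so we do not prove the statement about algebras in the conjecture of \cite{BBASV}. We also do not treat $\ell\le d$, or compute the nontrivial isotypic components of $F$.

Section \ref{sec:q} constructs the family and the functors. Section \ref{sec:iso} proves Theorem \ref{thm:center}. Section \ref{sec:asf} proves Theorem \ref{thm:main} and Corollary \ref{cor:geom}.

\section{The small quantum group}\label{sec:q}

\subsection{Definitions and known results}

Fix a root $q^{1/f}$, of order $\ell$ in case (O) and $2\ell f$ in case (E). Then $\Lambda$ is the radical of $q^{2(\cdot,\cdot)}$ on $P$. Let $\cC,\cB,\cT$ be the categories of integrable $P$-graded modules over Lusztig's divided power algebra, its Borel part and its toral part. Write $\chi_\mu$ for the one-dimensional object of $\cB$ or $\cT$ of weight $\mu$. Let $T\subset B\subset H$ be the corresponding torus and Borel subgroup. We use the following facts; see \cite{Lu,DL} for (O) and \cite{Ne} for arbitrary order.

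\begin{itemize}
\item[(F1)] Quantum Frobenius embeds $\operatorname{Rep}H$, $\operatorname{Rep}B$, $\operatorname{Rep}T$ centrally in $\cC,\cB,\cT$. The de-equivariantizations $\bar\cC,\bar\cB,\bar\cT$ are ind-completed finite tensor categories, and $\bar\cC$ is the category of $\fu$-modules. Their Frobenius--Perron dimensions are $|P/\Lambda|N^2$, $|P/\Lambda|N$, $|P/\Lambda|$, where $N=\prod_{\alpha>0}\ell_\alpha$. The braided categories $\bar\cC$ and $\bar\cT$ are non-degenerate. The quantum function algebras of $\cC$ and $\cB$ are finite and flat over their Frobenius subalgebras.
\item[(F2)] The Steinberg module $\St$ is simple and projective in both $\cC$ and $\bar\cC$. In $\bar\cB$ it is projective and is the injective hull of a character.
\end{itemize}

Write $\cZ(\cD)$ for the Drinfeld center of $\cD$. The forgetful functor $\cZ(\cD)\to\cD$ has the left adjoint $V\mapsto\int^YY^*\otimes V\otimes Y$. We denote it by $L,L',\bar L,\bar L'$ for $\cD=\cC,\cB,\bar\cC,\bar\cB$. The objects $\cO=L\mathbf 1$ and $\cO'=L'\mathbf 1$ are the two quantum function algebras with the adjoint action. Restriction of functions gives a surjection $LV\to L'V$.

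The $R$-matrix gives braided functors $V\mapsto V^\pm$ from $\cC$ and $\cC^{\rm rev}$ to $\cZ(\cC)$, whose images centralize each other. One leg of the $R$-matrix lies in the Borel part. Hence one of these functors, say $V\mapsto V^+$, is also defined with values in $\cZ(\cB)$. Its image there is centralized by the braided functor $\cT^{\rm rev}\to\cZ(\cB)$, $\chi\mapsto\chi^-$, given by the diagonal part of the $R$-matrix. For $V\in\cC$ we have $LV=V^+\otimes\cO$ and $L'V=V^+\otimes\cO'$.

Recall from \cite{Ma} that $\cO$ is an algebra in $\cC$, the reflection equation algebra. Double braiding with the objects $V^+$ makes every object of $\cZ(\cC)$ or $\cZ(\cB)$ a left $\cO$-module. This identifies $\cZ(\cC)$ with the category of left $\cO$-modules in $\cC$. Using the objects $V^-$ instead identifies it with the category of right $\cO$-modules in $\cC$, and the right action on $V^+\otimes M$ is then through $M$.

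The partial quantum trace of the double braiding with $V^-$ is an endomorphism $\theta_V$ of the identity functor of $\cZ(\cC)$. In the same way, $\chi_\mu^-$ gives an endomorphism $\theta_\mu$ of the identity functor of $\cZ(\cB)$. We obtain actions of $\C[P]^W$ and $\C[P]$, which commute with the functors $V^+\otimes-$. Under $\End(\cO)=\Hom_\cC(\mathbf 1,\cO)$, the element $\theta_V$ is the quantum character of $V$, and likewise for $\theta_\mu$. Quantum characters are additive in exact sequences, so $LV\to L'V$ is $\C[P]^W$-linear.

The objects $\cO,\cO'$ and these actions have flat deformations $\cO_v,\cO'_v$ over the local ring $\mathbb O$ of $\C[v^{\pm1/f}]$ at $q^{1/f}$. Let $\Ind$ denote induction from the quantum Borel, and $R^i\Ind$ its derived functors. We need three further results.

\begin{itemize}
\item[(F3)] The ring $\cO_v$ is noetherian \cite{BR,LTV}. There is a central element $c\in\C[H]\subset\cO$ with $c(1)\ne0$ such that $\cO[c^{-1}]$ is the even De Concini--Kac algebra \cite{LTV}. The latter has finite global dimension, by the filtration of \cite{DK}.
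\item[(F4)] The functors $R^i\Ind$ vanish for large $i$, preserve finiteness over $\mathbb O$, and commute with tensoring by $\mathbb O$-flat modules of the quantum group \cite{APW,LTV}.
\item[(F5)] Over the fraction field of $\mathbb O$, we have $R^i\Ind\cO'_v=0$ for $i>0$, and the natural map $\cO_v\otimes_{\C[P]^W}\C[P]\to\Ind\cO'_v$ is an isomorphism. This is the computation of global quantum differential operators for generic parameter \cite{BK,Ta}.
\end{itemize}

\begin{lemma}\label{lem:fact}
The functor $V\boxtimes Y\mapsto V^+\otimes Y^-$ gives equivalences
$$\bar\cC\boxtimes\bar\cC^{\rm rev}\cong\cZ(\bar\cC),\qquad \bar\cC\boxtimes\bar\cT^{\rm rev}\cong\cZ(\bar\cB).$$
\end{lemma}
\begin{proof}
In each case the source is non-degenerate. The Hopf pairing on its coend is pulled back from the coend of the image category, so the map between these coends is injective. The image therefore has Frobenius--Perron dimension at least that of the source. By (F1), the source and the target have equal dimension. So the functor is surjective, and hence an equivalence \cite[\S6.3]{EGNO}.
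\end{proof}

\subsection{Two families of algebras}

Let $(\cD,\Gamma)$ be $(\cC,H)$ or $(\cB,B)$. For $M,M'\in\cZ(\cD)$, with $M$ finitely generated, put
$$\uHom(M,M')=\Hom_{\cZ(\cD)}(M,M'\otimes\C[\Gamma]),$$
using the regular representation of $\Gamma$. This is a rational $\Gamma$-module. Double braiding with $\operatorname{Rep}\Gamma$ makes it a sheaf on $\Gamma$, equivariant for conjugation, and composition is $\C[\Gamma]$-bilinear. For $\mu\in\Lambda$, the operator $\theta_\mu$ is multiplication by the character $\mu$ of $B$.

Choose a finite-dimensional $\Pi=\St\otimes V_0\in\cC$ whose image in $\bar\cC$ is a projective generator. It is also projective in $\bar\cB$. Define
$$A=\uEnd(L\Pi),\qquad A'=\uEnd(L'\Pi),\qquad E_\nu=\uHom(L'\Pi,L'\chi_\nu).$$
The surjection $L\Pi\to L'\Pi$ induces a $B$-equivariant algebra map $A\to A'$, linear over $\C[H]$ and $\C[P]^W$. The functor $\uHom(L\Pi,-)=\Hom_{\bar\cC}(\Pi,-)$ is exact, faithful and cocontinuous. It thus identifies $\cZ(\cC)$ with the category of $H$-equivariant right $A$-modules.

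\begin{lemma}\label{lem:fib}
$A$ is a vector bundle on $H$, and $A'$ and $E_\nu$ are vector bundles on $B$. Their fibers at $1$ are $\End(\bar L\Pi)$, $\End(\bar L'\Pi)$ and $\Hom(\bar L'\Pi,\bar L'\chi_\nu)$.
\end{lemma}
\begin{proof}
We write $L$ for either left adjoint. As a vector space, $LV$ is $V$ tensored with the quantum function algebra. Up to signs depending on weights, $\C[\Gamma]$ acts by multiplication by the Frobenius subalgebra. So $LV$ is finite and flat over $\C[\Gamma]$ by (F1). The functor $\Hom_{\bar\cD}(\Pi,-)$ is exact and commutes with colimits and with $\operatorname{Rep}\Gamma$. It therefore preserves these properties and commutes with taking the fiber at $1$.

An object of $\cZ(\cD)$ is killed by the ideal of $1\in\Gamma$ exactly when it centralizes $\operatorname{Rep}\Gamma$. Such objects are the $\Gamma$-equivariant objects of $\cZ(\bar\cD)$. Hence the fiber of $LV$ and the object $\bar LV$ corepresent the same functor.
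\end{proof}

Let $K$ be the henselization of $\C[H]^H$ at $1$, and denote base change to $K$ by a subscript. Every nonempty closed $H$-stable subset of $H_K$ contains $1$. So does every nonempty closed $T$-stable subset of $B_K$. Consequently:
\begin{itemize}
\item[(N)] An equivariant coherent sheaf on $H_K$ or $B_K$ with zero fiber at $1$ vanishes.
\end{itemize}
Put $T^\vee=\operatorname{Spec}\C[P]$. It is a finite \'etale cover of $T$.

\begin{proposition}\label{prop:st}
There is an invariant central idempotent $\epsilon\in A_K$, with central image in $A'_K$, such that $\sA=A_K\epsilon$ and $\sA'=A'_K\epsilon$ have the following properties.
\begin{itemize}
\item[(a)] The fiber of $\sA$ at $1$ is the endomorphism algebra of an $H$-equivariant projective generator of $\bar\cC$.
\item[(b)] $\sA'$ is the endomorphism algebra of a $B$-equivariant vector bundle of everywhere positive rank on $B_K\times_TT^\vee$. Here $\C[P]$ acts through the $\theta_\mu$.
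\item[(c)] If $M$ is a finitely generated equivariant right $A$-module, then $M_K\epsilon$ has finite projective dimension over $\sA$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:fact} and (F2), the objects $\St^+\otimes Y^-$ form a direct summand of $\cZ(\bar\cC)$, and likewise of $\cZ(\bar\cB)$. Call these the Steinberg summands. By non-degeneracy, the block idempotent of $\St$ in $\bar\cC$ is the action, by double braiding, of a morphism $\mathbf 1\to\bar L\mathbf 1$. Its left action projects onto the Steinberg summand in both centers. Since $\bar L\Pi\to\bar L'\Pi$ is a map of left modules, the fiber of $A\to A'$ matches the two projections.

The finite $K$-algebra $A_K^H$ surjects onto the invariants of the fiber. So the projection lifts to an invariant idempotent $\epsilon$. By (N), $\epsilon A_K(1-\epsilon)$ and $(1-\epsilon)A_K\epsilon$ vanish, and the same holds for $A'_K$.

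(a) We have $\Hom(\bar L\Pi,\St^+\otimes Y^-)=\Hom_{\bar\cC}(\St^*\otimes\Pi,Y)$. Hence the fiber of $\sA$ is $\End_{\bar\cC}(\St^*\otimes\Pi)$. The object $\St^*\otimes\Pi$ is an equivariant projective generator.

(b) The Steinberg summand of $\cZ(\bar\cB)$ is semisimple, with simple objects $\St^+\otimes\chi_\mu^-$ for $\mu\in P/\Lambda$. By (F2), their images in $\bar\cB$ are the injective hulls of all the characters. Every character is a composition factor of $\Pi$ in $\bar\cB$. By adjunction, then, all these simple objects occur in $\bar L'\Pi$. Also by adjunction, the Steinberg components of the $\bar L'\chi_\nu$ are exactly these simple objects, as $\nu$ runs over representatives of $P/\Lambda$. Thus
$$\sA'\longrightarrow\prod_\nu\End_{B_K}\big((E_\nu)_K\epsilon\big)^{\rm op}$$
is an isomorphism at $1$. By Lemma \ref{lem:fib} and (N), it is an isomorphism.

On $\St^+\otimes\chi_\mu^-$, the operator $\theta_\eta$ is $q^{\pm2(\eta,\mu)}$ times a scalar independent of $\mu$. These eigenvalues separate the classes $\mu\in P/\Lambda$. By (N) again, $\C[B_K]\otimes_{\C[\Lambda]}\C[P]$ maps isomorphically to the center of $\sA'$.

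(c) View $M$ as a right $\cO$-module in $\cC$. Resolve it by modules $\Pi_j\otimes\cO$ with $\Pi_j$ finite-dimensional and projective. As $\Hom_\cC(\mathbf 1,\St\otimes-)$ is exact, for $Y\in\cC$ we get
$$\Ext^i_{\cZ(\cC)}(M,\St^+\otimes Y^-)=\Hom_\cC\big(\mathbf 1,\St\otimes\Ext^i_\cO(M,Y^-)\big).$$
The element $c$ of (F3) acts on $Y^-$ by $c(1)\neq0$. So this group vanishes for $i>n$, where $n$ is the global dimension of $\cO[c^{-1}]$.

The maximal semisimple quotient $S$ of the fiber of $\sA$ is an equivariant module of the form $\St^+\otimes Y^-$. So are its tensor products with $H$-modules. Hence $\Ext^i_A(M,S)=0$ for $i>n$. The $n$-th syzygy in an equivariant projective resolution of $M_K\epsilon$ is therefore projective at $1$. Its non-projective locus is closed and $H$-stable, hence empty.
\end{proof}

\subsection{Localization and global sections}

Let $\widetilde H=H\times^BB\to H$ be the Grothendieck--Springer resolution. The algebra $\sA'$ defines an equivariant sheaf of algebras $\cA'$ on $\widetilde H_K$, which receives a map from $\sA$. By Proposition \ref{prop:st}(b), $\Perf(\cA')\cong\Perf(\cY)$, where $\cY=\widetilde H_K\times_TT^\vee$. We have equivariant functors
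$$\pi^*=-\otimes^{\mathbf L}_\sA\cA':\Perf(\sA)\to\Perf(\cY),\qquad \pi_*=\mathbf R\Gamma:\Perf(\cY)\to\Perf(\sA),$$
linear over $\C[H_K]$ and $\C[P]^W$. The second is well defined because $\Perf(\cA')$ is generated by the twists of $\cA'$ by equivariant line bundles. Proposition \ref{prop:st}(c) applies to the cohomology of these twists. The composite $\pi_*\pi^*$ is the tensor product with the complex of bimodules $\mathbf R\Gamma(\cA')$, on which $\C[P]$ acts.

Let $\mathcal G$ be the abelian category of finitely generated objects of $\cZ(\cC)$ equipped with an action of $\C[P]$. For $M\in\mathcal G$, the algebra $A=\Hom_{\bar\cC}(\Pi,\Pi\otimes\cO)$ acts on $\Pi^+\otimes M$ through the left $\cO$-module structure of $M$. Therefore
$$\beta(M)=\epsilon\,\uHom(L\Pi,\Pi^+\otimes M)_K\,\epsilon$$
is an exact functor from $\mathcal G$ to equivariant $\sA$-bimodules with an action of $\C[P]$. Each $\beta(M)$ is perfect as a right module, by Proposition \ref{prop:st}(c).

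\begin{proposition}\label{prop:class}
The objects $R^i\Ind\cO'$ lie in $\mathcal G$, and $H^i(\widetilde H_K,\cA')\cong\beta(R^i\Ind\cO')$. Moreover,
$$\sum_i(-1)^i[R^i\Ind\cO']=[\cO\otimes_{\C[P]^W}\C[P]]\quad\text{in }K_0(\mathcal G).$$
\end{proposition}
\begin{proof}
By (F3), $\cO'_v$ has a resolution by Borel-equivariant modules $\cO_v\otimes V_j$ with $V_j$ finite over $\mathbb O$. By (F4) and descending induction on $i$, the $\cO_v$-modules $M^i=R^i\Ind\cO'_v$ are finitely generated. Let $\hbar$ be a uniformizer of $\mathbb O$, and write $M[\hbar]$ for its kernel on $M$. There are exact sequences
$$0\to M^i/\hbar\to R^i\Ind\cO'\to M^{i+1}[\hbar]\to0.$$
The function $\sigma(M)=[M/\hbar]-[M[\hbar]]\in K_0(\mathcal G)$ is additive. It vanishes on modules killed by $\hbar$, and so on all finitely generated torsion modules. The alternating sum in the statement is $\sum(-1)^i\sigma(M^i)$. By (F5), this equals $\sigma(\cO_v\otimes_{\C[P]^W}\C[P])$. Since $\C[P]$ is free over $\C[P]^W$, this is the asserted class.

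It remains to compare the cohomology groups. The functors $\Ind_B^H\Hom_{\bar\cB}(\Pi,-)$ and $\Hom_{\bar\cC}(\Pi,\Ind(-))$ agree, since both are right adjoint to $\Pi\otimes-:\operatorname{Rep}H\to\cB$. Both $\Hom$ functors are exact, and the first preserves injectives. Deriving, and using the tensor identity, gives
$$R^i\Ind_B^HA'=R^i\Ind_B^H\Hom_{\bar\cB}(\Pi,\Pi\otimes\cO')=\Hom_{\bar\cC}(\Pi,\Pi\otimes R^i\Ind\cO').$$
Because $\cO\to\cO'$ is a surjection of left $\cO$-modules, left multiplication by $A$ on $A'$ is given by the formula used for $\beta$. Both actions of $A$ are thus built from half-braidings with objects of $\cC$. The tensor identity carries these half-braidings to $R^i\Ind\cO'$. So the isomorphism respects the bimodule structures, and by naturality it respects $\C[P]$.
\end{proof}

\section{The isospectral commuting variety}\label{sec:iso}

\subsection{Definitions}

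Let $\ft\subset\fb\subset\fh$ be the Lie algebras of $T\subset B\subset H$, and let $\mathfrak C\subset\fh^2$ be the reduced variety of commuting pairs. The isospectral commuting variety is $\mathfrak X=(\mathfrak C\times_{\ft^2/W}\ft^2)_{\rm red}$. We write its points as $(X_1,X_2,x_1,x_2)$. It is irreducible, and $H\cdot\ft^2$ is dense in it. The coordinate ring $R$ of its normalization is a positively graded domain. We use two results of Ginzburg \cite[\S2 and Theorem 1.6.1]{Gi}.
\begin{itemize}
\item[(G1)] Let $\mathfrak C_j$ and $\mathfrak X_j$ be the open sets where $X_j$ is regular. Then $\mathfrak X_j=\mathfrak C_j\times_{\ft/W}\ft$ is smooth, and the complement of $\mathfrak X_1\cup\mathfrak X_2$ has codimension at least two.
\item[(G2)] On $H\times^B(\fb\times\fb)$, view the commutator as a section of the bundle with fiber $[\fb,\fb]$. The hypercohomology of its Koszul complex is the algebra $R$, concentrated in degree zero.
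\end{itemize}

\subsection{Twisted cocenters}

Let $\mathcal P$ be $\Perf(\sA)$ or $\Perf(\cY)$. After extension of scalars to $\C[H]$, the tautological point $g$ of $H$ is an autoequivalence of $\mathcal P$. Let $\cS(\sA)$, respectively $\cS(\cY)$, be the zeroth Hochschild homology relative to $\C[H]$ with coefficients in $g$. It is an equivariant module over $\C[H_K\times H]$, with $g$ as the second variable. The following properties are standard \cite{Ke,BFN,HSS}.
\begin{itemize}
\item[(T1)] An equivariant $\C[H_K]$-linear dg functor, together with an equivariant natural endomorphism, induces a map of these modules. This is compatible with composition and additive in exact triangles.
\item[(T2)] $\cS(\sA)$ is the quotient of $\sA\otimes\C[H]$ by the twisted commutators $ab-b\,g(a)$. In particular, its fiber at $(1,1)$ is the cocenter of the fiber of $\sA$ at $1$.
\item[(T3)] $\cS(\cY)$ is $H^0$ of the structure sheaf of the derived scheme $\{(y,g)\mid gy=y\}$. The class of an equivariant vector bundle is the trace of $g$ on its fibers.
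\end{itemize}
We keep the names $\pi^*,\pi_*$ for the induced maps. For $\theta\in\C[P]$, put $\Tr\theta=\sum_{w\in W}w\theta$.

\begin{lemma}\label{lem:split}
For $s\in\cS(\sA)$ and $\theta\in\C[P]$, we have $\pi_*(\theta\cdot\pi^*s)=(\Tr\theta)\,s$.
\end{lemma}
\begin{proof}
The left side is the operator induced by the pair $(\mathbf R\Gamma(\cA'),\theta)$, applied to $s$. By (T1), the operator induced by $(\beta(M),\theta)$ depends only on $[M]\in K_0(\mathcal G)$. Filter $\mathbf R\Gamma(\cA')$ by truncations and apply Proposition \ref{prop:class}. We may then replace it by
$$\beta(\cO\otimes_{\C[P]^W}\C[P])=\sA\otimes_{\C[P]^W}\C[P].$$
This is a sum of $|W|$ copies of the diagonal bimodule. The element $\theta$ acts on it by a matrix with central entries and trace $\Tr\theta$.
\end{proof}

A hat will denote completion at $(1,1)\in H\times H$, or at the origin of $\fh^2$. We identify the two by the exponential map. Let $\C[\Lambda]$ act on $\widehat R$ through $\exp(x_1)$, and put
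$$R'=\widehat R\otimes_{\C[\Lambda]}\C[P],$$
with the diagonal action of $W$.

\begin{lemma}\label{lem:Y}
We have $\widehat\cS(\cY)\cong R'$, and $s_0=\pi^*(1)$ is an $H$-invariant unit of $R'$.
\end{lemma}
\begin{proof}
By \'etale base change, it is enough to consider $\widetilde H$ in place of $\cY$. The derived scheme in (T3) is then the locus in $H\times^B(B\times B)$ where the group commutator equals $1\in B$. It is proper over $H\times H$. By the theorem on formal functions, we may work in the formal neighborhood of $H/B$.

There $\log[e^{X_1},e^{X_2}]=\Psi\cdot[X_1,X_2]$, where $\Psi$ is an invertible series in $\operatorname{ad}X_1$ and $\operatorname{ad}X_2$. So the structure sheaf is the Koszul complex of the section $[X_1,X_2]$ of the bundle with fiber $\fb$. This complex has a filtration whose $i$-th piece is the complex of (G2) tensored with $\wedge^i\ft^*[i]$. That piece has cohomology only in degree $-i$. Hence $H^0=\widehat R$.

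The element $s_0$ is the class of the equivariant vector bundle of Proposition \ref{prop:st}(b). Its values at the closed points of the semilocal ring $R'$ are the ranks of that bundle, which are nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
By Lemma \ref{lem:split}, $\pi_*\pi^*=|W|$. So $\pi_*$ is surjective, and $\pi^*$ identifies $\widehat\cS(\sA)$ with a direct summand of $R'$. In particular, $\widehat\cS(\sA)$ is a torsion-free module over the completion of $\C[\mathfrak C]$. This completion is a subring of the normal local domain $\widehat R$. Let $\mathbb K$ be its fraction field. By (G1),
$$R'\otimes\mathbb K=\mathbb K\otimes_{\C[\Lambda]^W}\C[P].$$
Thus $R'\otimes\mathbb K$ is spanned over $\mathbb K$ by the elements $\theta s_0$ with $\theta\in\C[P]$. Similarly, $(R')^Ws_0\otimes\mathbb K$ is spanned by those with $\theta\in\C[P]^W$.

Lemma \ref{lem:split} gives $\pi^*\pi_*(\theta s_0)=(\Tr\theta)s_0$. Hence $\pi^*\widehat\cS(\sA)$ and $(R')^Ws_0$ have the same generic fiber. Both are direct summands of the torsion-free module $R'$, so they coincide. We obtain an equivariant isomorphism $\widehat\cS(\sA)\cong(R')^W$.

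Now take fibers at $(1,1)$, and let $\sA_1$ be the fiber of $\sA$. By (T2),
$$\sA_1/[\sA_1,\sA_1]\cong(F\otimes_{\C[\Lambda]}\C[P])^W\cong(F\otimes\C[P/\Lambda])^W.$$
The second isomorphism sends $1\otimes e^\mu$ to $\exp(\mu(x_1))\otimes e^{\mu+\Lambda}$. This makes sense because $\mu(x_1)$ is nilpotent in $F$.

By Proposition \ref{prop:st}(a), $Z(\sA_1)=Z(\fu)$. Since $\bar\cC$ is factorizable and pivotal, its projective objects carry a non-degenerate modified trace, unique up to a scalar \cite{GR}. The group $H$ has no nontrivial characters, so this trace is an $H$-invariant symmetrizing form on $\sA_1$. It identifies the cocenter of $\sA_1$ with $Z(\fu)^*$.
\end{proof}

\section{Affine Springer fibers}\label{sec:asf}

\subsection{The invariant part of the fiber}

For a reflection $s_\alpha\in W$, we also write $\alpha$ for a linear form on $\ft$ defining its hyperplane. Put $I_\alpha=(\alpha(x_1),\alpha(x_2))\subset\C[\ft^2]$ and
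$$D=\{\phi\in\ft\otimes\C[\ft^2]\mid\alpha(\phi)\in I_\alpha\text{ for all }\alpha\}.$$
Let $J\subset\C[\ft^2]$ be the ideal generated by the pairings $(x_1,\phi)$ and $(x_2,\phi)$ for $\phi\in D$.

\begin{lemma}\label{lem:inv}
There is an isomorphism of $W$-modules $F^H\cong\C[\ft^2]/J$.
\end{lemma}
\begin{proof}
The diagonal map $\ft^2\to\mathfrak X$ meets the smooth locus, so it lifts to the normalization. Since $H\cdot\ft^2$ is dense, restriction gives $R^H=\C[\ft^2]$ and an embedding $(\fh\otimes R)^H\subset\ft\otimes\C[\ft^2]$. By complete reducibility, the kernel of $R^H\to F^H$ is spanned by the pairings of $X_1$ and $X_2$ with $(\fh\otimes R)^H$. It is therefore enough to show that $(\fh\otimes R)^H=D$.

Let $p_i$ be the basic invariants. Write $\phi\in\ft\otimes\C[\ft^2]$ as $\sum\phi_i\nabla p_i(x_1)$, with rational coefficients $\phi_i$. It extends to the rational covariant $\sum\phi_i\nabla p_i(X_1)$ on $\mathfrak X$.

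On $\mathfrak X_1$, the gradients $\nabla p_i(X_1)$ form a basis of the centralizer of $X_1$, by Kostant's theorem. Writing $X_2=\sum c_i\nabla p_i(X_1)$ gives a smooth surjection $(x_1,c)$ from $\mathfrak X_1$ to an affine space, and $x_2=\sum c_i\nabla p_i(x_1)$. So the covariant is regular on $\mathfrak X_1$ if and only if each $\phi_i$ is polynomial in $(x_1,c)$.

By Saito's theorem, the $\nabla p_i$ form a basis of the polynomial vector fields on $\ft$ tangent to all reflection hyperplanes. The condition therefore says that $\alpha(\phi)$ vanishes at $(x_1,\sum c_i\nabla p_i(x_1))$ whenever $\alpha(x_1)=0$. For generic $x_1\in\ker\alpha$, the gradients span $\ker\alpha$. So the condition is $\phi\in D$. The same argument applies to $\mathfrak X_2$. Normality and (G1) finish the proof.
\end{proof}

Let $\Fl^{ts}$ be the affine Springer fiber of $ts$ in the affine flag variety of the simply connected cover of $G$. Its homology has two commuting actions of $W_{\rm af}=W\ltimes Q$. These are the centralizer-monodromy action, or dot action, and the Springer action. Let $\mathsf M$ be the space of coinvariants of $H_*(\Fl^{ts})$ for the dot action. By \cite[Theorems 1.1 and 1.2]{BAL}, for the Springer action of $W$,
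\begin{equation}\label{eq:BAL}
\mathsf M\cong\C[Q/(h+1)Q].
\end{equation}

\begin{proposition}\label{prop:asf}
As $W$-modules, $\mathsf M\cong F^H\otimes\sgn$. The Springer action of $Q$ on $\mathsf M$ is unipotent.
\end{proposition}
\begin{proof}
Let $M$ be the Borel--Moore homology of $\Fl^{ts}$, equivariant for the maximal torus. We recall its description from \cite{GKM,BAL}. It is free over $\C[\ft]$, with fiber $H_*(\Fl^{ts})$ at $0$. Localization embeds it in $\C(\ft)\rtimes W_{\rm af}$. The dot action becomes left multiplication, and the Springer action becomes right multiplication.

The fixed locus of the subtorus with Lie algebra $\ker\alpha$ is a disjoint union of infinite chains of projective lines. Their vertex sets are the cosets $\langle s_\alpha,e^\alpha\rangle w$. Being free, $M$ is the intersection of its localizations at height one primes. So it consists of the finite sums with at most simple poles along the hyperplanes, whose residues add up to zero on each chain. With $\Delta=\prod_{\alpha>0}\alpha(x_1)$, this says
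$$M=\Big\{\Delta^{-1}\sum_{w\in W}m_ww\ \Big|\ m_w\in\C[\ft]\otimes\C[Q],\ \ m_w+m_{s_\alpha w}\in(\alpha(x_1),\,e^\alpha-1)\Big\}.$$

Complete at $x_1=0$ and at the augmentation ideal of $\C[Q]$, and let $x_2$ be the logarithmic coordinate on $\operatorname{Spec}\C[Q]$. The ideal in the last formula becomes $I_\alpha$, and $\mathsf M=(\widehat M/(x_1,x_2)\widehat M)^W$. For a $W$-module $U$, the invariants $(U\otimes\widehat M)^W$ are the elements
$$\Delta^{-1}\sum_w\sgn(w)\,w(\phi)\,w,$$
where $\phi\in U\otimes\C[[\ft^2]]$ satisfies $\phi\equiv s_\alpha\phi\pmod{I_\alpha}$ for all $\alpha$. For $U=\C$ this condition is empty. For $U=\ft$ it says $\phi\in\widehat D$.

The $W$-invariants of $(x_1,x_2)\widehat M$ are spanned by the pairings of $x_1$ and $x_2$ with $(\ft\otimes\widehat M)^W$. Hence $\mathsf M\cong\C[[\ft^2]]/\widehat J$, which is $F^H$ by Lemma \ref{lem:inv}. Right multiplication by $w\in W$ sends $\phi$ to $\sgn(w)w^{-1}\phi$. Right multiplication by $\mu\in Q$ multiplies $\phi$ by $\exp(\mu(x_2))$, which is a unipotent operator.
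\end{proof}

\subsection{The dimension formula}

We recall a fact from \cite{So}. If $m$ is prime to $h$, and $Q'$ is a root lattice with Weyl group $W$, then $w\in W$ has exactly $m^{\dim\ft^w}$ fixed points on $Q'/mQ'$. The next lemma replaces the use of the Chinese remainder theorem in \cite{HKL}.

\begin{lemma}\label{lem:count}
As $W$-modules, $\C[P/Q_\ell]\otimes\C[Q/(h+1)Q]\cong\C[P/(h+1)Q_\ell]$.
\end{lemma}
\begin{proof}
Fix $w\in W$ and let $C=Q_\ell/(1-w)Q_\ell$, a group of rank $\dim\ft^w$. The number of fixed points of $w$ on $Q_\ell/(h+1)Q_\ell$ is $|C/(h+1)C|$. It also equals $(h+1)^{\dim\ft^w}$, so the torsion of $C$ has order prime to $h+1$.

Suppose that $\lambda\in P$ is fixed by $w$ modulo $Q_\ell$. The class of $(1-w)\lambda$ in $C$ is torsion,hence divisible by $h+1$. So $\lambda$ can be changed by an element of $Q_\ell$ to become fixed modulo $(h+1)Q_\ell$. Thus the sequence
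$$0\to Q_\ell/(h+1)Q_\ell\to P/(h+1)Q_\ell\to P/Q_\ell\to0$$
remains exact on $w$-fixed points, and the two characters agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:center}, Proposition \ref{prop:asf} and \eqref{eq:BAL} give
\begin{equation}\label{eq:dim}
\dim Z(\fu)^H=\dim\Hom_W\big(\sgn,\ \C[P/\Lambda]\otimes\C[Q/(h+1)Q]\big).
\end{equation}
In case (O) we have $P/Q_\ell\cong P/\ell P\times P/Q$. So in both cases $\C[P/Q_\ell]$ is a sum of $[\Lambda:Q_\ell]$ copies of $\C[P/\Lambda]$. By Lemma \ref{lem:count}, $[\Lambda:Q_\ell]\dim Z(\fu)^H$ is the multiplicity of $\sgn$ in $\C[P/(h+1)Q_\ell]$.

The stabilizers of points of $P/(h+1)Q_\ell$ are generated by reflections. This multiplicity is therefore the number of free orbits of $W\ltimes(h+1)Q_\ell$ on $P$, which is $|P\cap(h+1)\mathbf a|$.

In case (O) with $\ell$ prime to $h$, we have $P/\Lambda\cong Q/\ell Q$. By the Shephard--Todd formula, \eqref{eq:dim} then equals
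$$\frac1{|W|}\sum_w\sgn(w)\big((h+1)\ell\big)^{\dim\ft^w}=\frac1{|W|}\prod_i\big((h+1)\ell-e_i\big).$$
The map $e_i\mapsto h-e_i$ permutes the exponents, which gives the Catalan number.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
Here $Q_\ell=\ell Q$. We use the decomposition in \cite[\S2]{HKL} and \cite[\S2]{BBASV}, whose proof holds for every $\ell$. The components of $\Gr^\zeta$ are partial affine flag varieties, indexed by the orbits of $W\ltimes\ell Q$ on $P$. The group $\Lambda/\ell Q$ permutes them freely. The component of $\lambda$ meets $\Gr^{\gamma,\zeta}$ in an affine Spaltenstein fiber. The cohomology of this fiber is the sign-isotypic part of $H^*(\Fl^{ts})$ for the Springer action of the stabilizer $W_\lambda\subset W\ltimes\ell Q\cong W_{\rm af}$.

The lattice acts unipotently on $\mathsf M$. So the character of the finite group $W_\lambda$ on $\mathsf M$ is that of its image in $W$, which is the stabilizer of $\lambda+\Lambda$. Summing over orbits and applying Frobenius reciprocity gives
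$$\dim H^*(\Gr^{\gamma,\zeta})^{W\ltimes\Lambda}=\dim\Hom_W(\sgn,\C[P/\Lambda]\otimes\mathsf M).$$
By \eqref{eq:BAL}, this is \eqref{eq:dim}.
\end{proof}

\begin{example}
For $\mathfrak{sl}_n$, Theorem \ref{thm:main} gives
$$\dim Z(\fu)^H=\frac1{(n+1)\ell}\binom{(n+1)\ell}{n}\ \text{ in case (O)},\qquad \binom{(n+1)\ell-1}{n-1}\ \text{ in case (E)}.$$
For $n=2$, the second number is the value $3\ell-1$ of \cite{FGST}. For $n=4$ and $\ell=3$, where there is no regular block, the first number is $91$.
\end{example}

\begin{example}
In case (E) with $p\ge2$, the invariant center has dimension $\binom{(2n+1)p-1}{n}$ for $\mathfrak{sp}_{2n}$ and $\ell=2p$. It has dimension $\lfloor(7p-2)^2/4\rfloor$ for $G_2$ and $\ell=3p$.
\end{example}

\begin{thebibliography}{BBASV}
\bibitem[APW]{APW} H. H. Andersen, P. Polo, K. Wen, Representations of quantum algebras, Invent. Math. 104 (1991).
\bibitem[BK]{BK} E. Backelin, K. Kremnizer, Quantum flag varieties, equivariant quantum $\mathcal D$-modules, and localization of quantum groups, Adv. Math. 203 (2006).
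\bibitem[BR]{BR} S. Baseilhac, P. Roche, Unrestricted quantum moduli algebras II, SIGMA 20 (2024).
\bibitem[BCHN]{BCHN} D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, Coherent Springer theory and the categorical Deligne--Langlands correspondence, Invent. Math. 235 (2024).
\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis, D. Nadler, Integral transforms and Drinfeld centers in derived algebraic geometry, J. Amer. Math. Soc. 23 (2010).
\bibitem[BBASV]{BBASV} R. Bezrukavnikov, P. Boixeda Alvarez, P. Shan, E. Vasserot, A geometric realization of the center of the small quantum group, arXiv:2205.05951.
\bibitem[BL]{BL} R. Bezrukavnikov, A. Lachowska, The small quantum group and the Springer resolution, Contemp. Math. 433 (2007).
\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, Ann. of Math. 167 (2008).
\bibitem[BAL]{BAL} P. Boixeda Alvarez, I. Losev, Affine Springer fibers, Procesi bundles, and Cherednik algebras, arXiv:2104.09543.
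\bibitem[DK]{DK} C. De Concini, V. Kac, Representations of quantum groups at roots of 1, Progr. Math. 92 (1990).
\bibitem[DL]{DL} C. De Concini, V. Lyubashenko, Quantum function algebra at roots of 1, Adv. Math. 108 (1994).
\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor categories}, AMS, 2015.
\bibitem[FGST]{FGST} B. Feigin, A. Gainutdinov, A. Semikhatov, I. Tipunin, Modular group representations and fusion in logarithmic conformal field theories and in the quantum group center, Comm. Math. Phys. 265 (2006).
\bibitem[GR]{GR} A. Gainutdinov, I. Runkel, Projective objects and the modified trace in factorisable finite tensor categories, Compos. Math. 156 (2020).
\bibitem[Gi]{Gi} V. Ginzburg, Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs, Duke Math. J. 161 (2012).
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, Homology of affine Springer fibers in the unramified case, Duke Math. J. 121 (2004).
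\bibitem[HKL]{HKL} N. Hemelsoet, O. Kivinen, A. Lachowska, On the affine Springer fibers inside the invariant center of the small quantum group, arXiv:2205.09700.
\bibitem[HV]{HV} N. Hemelsoet, R. Voorhaar, On certain Hochschild cohomology groups for the small quantum group, arXiv:2104.05113.
\bibitem[HSS]{HSS} M. Hoyois, S. Scherotzke, N. Sibilla, Higher traces, noncommutative motives, and the categorified Chern character, Adv. Math. 309 (2017).
\bibitem[Ke]{Ke} B. Keller, Invariance and localization for cyclic homology of DG algebras, J. Pure Appl. Algebra 123 (1998).
\bibitem[LQ]{LQ} A. Lachowska, Y. Qi, The center of small quantum groups II: singular blocks, Proc. Lond. Math. Soc. 118 (2019).
\bibitem[LTV]{LTV} I. Losev, A. Tsymbaliuk, T. Vu, On De Concini--Kac forms of quantum groups, preprint.
\bibitem[Lu]{Lu} G. Lusztig, Quantum groups at roots of 1, Geom. Dedicata 35 (1990); \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
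\bibitem[Ma]{Ma} S. Majid, \emph{Foundations of quantum group theory}, Cambridge University Press, 1995.
\bibitem[Ne]{Ne} C. Negron, Quantum Frobenius and modularity for quantum groups at arbitrary roots of 1, arXiv:2311.13797.
\bibitem[Pr]{Pr} O. Propp, Ph.D. thesis, MIT, 2023.
\bibitem[Si]{Si} Q. Situ, Category $\mathcal O$ for hybrid quantum groups and non-commutative Springer resolutions, preprint.
\bibitem[So]{So} E. Sommers, A family of affine Weyl group representations, Transform. Groups 2 (1997).
\bibitem[Ta]{Ta} T. Tanisaki, Differential operators on quantized flag manifolds at roots of unity II, Nagoya Math. J. 214 (2014); III, Adv. Math. 392 (2021).
\bibitem[Vu]{Vu} T. Vu, Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category, arXiv:2606.26331.
\end{thebibliography}

\end{document}
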